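\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathbf e}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fM}{\mathfrak M}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\vec}[1]{\mathbf{#1}}

\begin{document}

\title[Forms in $1.85^d$ Variables]{On the Hasse Principle for Forms of Degree $d$ in $1.85^d$ Variables}
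\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an integral form of degree $d$ in $n$ variables whose singular locus has dimension $\sigma$. We show that for large $d$ the smooth locus of the hypersurface $F=0$ satisfies the Hasse principle and weak approximation as soon as
$$
n-\sigma\ge 1.85^d .
$$
Birch's theorem requires $n-\sigma>(d-1)2^d$, and its recent improvement by Diao and Wurzinger requires $n-\sigma\ge 2^{d+1}-3$. The proof compares the mean value and the typical value of a sum of Ramanujan sums on a random linear section. The former is controlled by exponential sums with square-free moduli, and the latter by an entropy inequality modulo prime powers.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem about Diophantine equations is to decide how many variables force an equation that is soluble everywhere locally to have a rational solution. Let $F\in\Z[X_1,\ldots,X_n]$ be a form of degree $d$ and put
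$$
\sigma=\dim\{\vec x\in\C^n:\ \nabla F(\vec x)=\vec 0\}.
$$
The form is \emph{nonsingular} if $\sigma=0$. It satisfies the \emph{smooth Hasse principle} if the existence of nonsingular zeros over $\R$ and over every $\Q_p$ implies the existence of a nonsingular rational zero. It satisfies \emph{weak approximation} if, in this situation, the rational zero can be taken arbitrarily close, as a projective point, to prescribed nonsingular zeros at finitely many places.

Birch~\cite{Birch} established the smooth Hasse principle for
$$
n-\sigma>(d-1)2^d .
$$
Browning and Prendiville~\cite{BP} replaced the factor $d-1$ by $d-\frac12\sqrt d$. Diao and Wurzinger replaced it by $d-\sqrt d+O(1)$ in~\cite{DW1}, and very recently~\cite{DW2} they reached the condition
$$
n-\sigma\ge 2^{d+1}-3 .
$$
All these thresholds have the shape $2^{d+o(d)}$, because the proofs difference $F$ about $d$ times and each difference costs a factor $2$. Far fewer variables are expected to suffice. Over $\F_q(t)$, with $q$ large and characteristic exceeding $d$, Hase-Liu~\cite{HL} needs only $O(d^2)$ variables for nonsingular forms. His argument uses the fact that the exponential sums in that setting are complete, which fails over $\Z$.

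Here we lower the base of the exponential over $\Q$. Let $\mu_0=0.2403\ldots$ be the positive root of
\begin{equation}\label{eq:mu}
\frac{(1+\mu)^{1+\mu}}{\mu^\mu}=2^{1-\mu/2},
\qquad\text{and put}\qquad
\lambda_0=2^{1-\mu_0/2}=1.8401\ldots .
\end{equation}

\begin{thm}\label{thm:rational}
For every $\lambda>\lambda_0$ there is $d_0(\lambda)$ such that every form $F\in\Z[X_1,\ldots,X_n]$ of degree $d\ge d_0(\lambda)$ satisfies the smooth Hasse principle and weak approximation, provided that
$$
n-\sigma\ge\lambda^d .
$$
\end{thm}

We deduce Theorem~\ref{thm:rational} from a result on integer points. It also gives the integral Hasse principle, with congruence conditions, for representations of integers by indefinite nonsingular forms.

\begin{thm}\label{thm:integral}
Let $\lambda>\lambda_0$ and let $F$ be a nonsingular integral form of degree $d\ge d_0(\lambda)$ in $n\ge\lambda^d$ variables, with a real zero $\boldsymbol\xi\ne\vec 0$. Let $\vec b\in\Z^n$ and $N,W\in\Z$ with $W\ge1$. Suppose that
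$$
f(\vec x)=F(\vec b+W\vec x)-N
$$
has a nonsingular zero in $\Z_p^n$ for every prime $p$. Then $f$ has infinitely many integer zeros in every open cone containing $\boldsymbol\xi$.
\end{thm}

We now describe the argument. Suppose that $f$ has no zero in a cube of side $B$. As in Jutila's circle method~\cite{Jut}, we form an average $J$ of Ramanujan sums $c_q$, where $q$ is a product of $k$ primes of size nearly $B$. The $q$-analogue of van der Corput's method shows that the mean of $J(f(\vec x))$ is negligible, at the cost of about $2^k$ variables. This method was applied to hypersurfaces by Heath-Brown~\cite{HB} and iterated by Marmon~\cite{Mar}. Its combination with moduli of Jutila's type is due to Diao and Wurzinger~\cite{DW2}, and Section~\ref{sec:sf} is a variant of their estimate. Their moduli must be almost as large as $B^d$.

We take only $k\approx0.88d$ primes. To compensate, we restrict $f$ to a random affine subspace of dimension $m\approx2(d-k)$. For almost all polynomials of degree $d$ in $m$ variables without a zero in the relevant box, the average of $J$ is close to \emph{minus} the Hardy--Littlewood main term. This is a variance calculation, in the spirit of the work on random equations in~\cite{BD,BLS}. We obtain a contradiction once we know that the restrictions of our fixed $f$ often avoid the exceptional polynomials. That is our main technical result, Lemma~\ref{lem:transfer}. It is proved by an entropy argument modulo prime powers, and needs only $\binom{d+m}{d}e^{o(d)}$ variables. Equation~\eqref{eq:mu} balances the two costs.

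We write $\e(z)=\exp(2\pi iz)$, and $\|z\|$ for the distance from $z$ to $\Z$. The only growing parameter is an integer $H$. Constants in $O$ and $\ll$ may depend on all the fixed data, including $f$, $n$ and $d$. From~\eqref{eq:sizes} onwards, $o(1)$ refers to $H\to\infty$.

\section{Parameters and Random Linear Sections}\label{sec:setup}

Until the end of Section~\ref{sec:proof2} we assume the hypotheses of Theorem~\ref{thm:integral}. Put
\begin{gather*}
s=\lceil d^{1/2}\rceil,\qquad m=\lceil\mu_0d\rceil,\qquad k=\lceil d-m/2\rceil+s+3,\\
\ell_1=\lceil 6d/\log_2d\rceil,\qquad \ell_2=3d,\qquad \ell=\ell_1+\ell_2,\qquad R=\binom{d+s+m-1}{d}.
\end{gather*}
Writing $|\nu|$ for the sum of the entries of a multi-index $\nu$, let
$$
\cN=\{\nu=(\nu',\nu'')\in\Z_{\ge0}^{\ell_1}\times\Z_{\ge0}^{\ell_2}:\ |\nu|<d,\ |\nu''|<s\}.
$$
As $d\to\infty$, Stirling's formula and~\eqref{eq:mu} show that $R$ and $2^k$ are both $\lambda_0^de^{o(d)}$, while $\#\cN\le\binom{d+\ell_1}{d}\binom{s+\ell_2}{s}=e^{o(d)}$. We can therefore choose $d_0(\lambda)$ so that
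\begin{equation}\label{eq:n}
n\ge R\,\#\cN\qquad\text{and}\qquad n\ge 6sd\,2^k,
\end{equation}
and also $R\le2^d$, $s\ge5$, $m\ge24$ and $2\le k\le d-3$.

For a large integer $H$ set
\begin{equation}\label{eq:sizes}
T=H^{s-1},\qquad B=H^s,\qquad X=B^d,\qquad Q=T^k,\qquad P=H^{1/10}.
\end{equation}
Since $X=T^{d+d/(s-1)}$ and $d/(s-1)\le s+2$, the choice of $k$ gives
\begin{equation}\label{eq:key}
T^mQ^2\ge X^2T .
\end{equation}

Fix an open cone containing $\boldsymbol\xi$. Choose $\vec c\in\Z^n$ such that $\vec c+[1,2)^n$ contains a large positive multiple of $\boldsymbol\xi$. Then the cube
$$
\fC=\vec c+[0,m+1]^n
$$
lies in the cone, avoids the origin and has a real zero of $F$ in its interior.

Let $\fB_0$ be the box of real $n\times(s+m)$ matrices whose $s$th column lies in $\vec c+[0,1)^n$ and whose other columns lie in $[0,1)^n$. Let
$$
Z=(\vec z_1,\ldots,\vec z_s,\vec y_1,\ldots,\vec y_m)
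$$
be a uniformly random integer matrix in $H\fB_0$, and put
$$
\vec x=\vec z_1+H\vec z_2+\ldots+H^{s-1}\vec z_s,\qquad Y=(\vec y_1,\ldots,\vec y_m).
$$
Thus $\vec x$ is uniform on the integer points of $B\vec c+[0,B)^n$ and independent of $Y$. Also $\vec x+Y\vec t\in B\fC$ for $\vec t\in[0,T]^m$.

A \emph{cell} is the set of $Z\in H\fB$ in a given residue class modulo $w$. Here $\fB\subseteq\fB_0$ is a box with nonempty interior, and $\fB$, $w$ and the class do not depend on $H$. Every cell has probability $\gg1$.

The integral form
$$
G_Z(\vec U)=F(U_1\vec b+WZ\vec U)-NU_1^d,\qquad \vec U=(U_1,\ldots,U_{s+m}),
$$
has $R$ coefficients, and
$$
G_Z(1,H,\ldots,H^{s-1},\vec t)=f(\vec x+Y\vec t).
$$
Fix $C\ge1$ such that these coefficients are bounded by $CH^d$ and $|f|\le CX$ on $B\fC$. Let $\cG$ be the set of all integral forms of degree $d$ in $\vec U$ with coefficients in $[-CH^d,CH^d]$. Then $\#\cG\ll H^{dR}$.

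Finally, fix a smooth function $\omega$ on $\R^m$, of integral $1$, which is positive on $(0,1)^m$ and zero elsewhere. For $\phi:\Z\to\C$ and $G\in\cG$ define
$$
\av{\phi}_G=T^{-m}\sum_{\vec t\in\Z^m}\omega(\vec t/T)\,\phi\bigl(G(1,H,\ldots,H^{s-1},\vec t)\bigr).
$$
We abbreviate $\av{\phi}_{G_Z}$ to $\av{\phi}_Z$.

\section{Exponential Sums with Square-free Moduli}\label{sec:sf}

We need the following bound of Katz~\cite{Katz}, whose case $r=0$ is due to Deligne~\cite[Th\'eor\`eme~8.4]{Del}.

\begin{lem}\label{lem:Katz}
Let $p>d$ be prime and let $g\in\F_p[X_1,\ldots,X_n]$ with $2\le\deg g\le d$. Suppose that the gradient of the leading form of $g$ vanishes on a subset of $\overline\F_p^{\,n}$ of dimension $r$. Then
$$
\sum_{\vec u\in\F_p^n}\e(g(\vec u)/p)\ll p^{(n+r)/2},
$$
with an implied constant depending only on $n$ and $d$.
\end{lem}

Let $\cQ$ be the set of products of $k$ distinct primes from $(T,2T]$.

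\begin{lem}\label{lem:vdC}
Let $q\in\cQ$ and $\gcd(a,q)=1$. Let $\vec t\ne\vec t'$ be integer points of $(0,T)^m$, and let $\theta:\Z^n\to\C$ satisfy $|\theta|\le1$. Then, uniformly in these data,
$$
\E\,\e\bigl(af(\vec x+Y\vec t)/q\bigr)\,\theta(\vec x+Y\vec t')\ll X^{-3}.
$$
\end{lem}

\begin{proof}
We may assume that $\tau=t_1-t_1'\ne0$. Fix $\vec y_2,\ldots,\vec y_m$ and denote the conditional expectation by $\Sigma$. Let $\chi$ be the indicator function of $B\vec c+[0,B)^n$. With $\vec h_1=\vec y_1$ and $\vec u=\vec x+t_1'\vec h_1$ we have
$$
\Sigma=B^{-n}\sum_{\vec u\in\Z^n}\E_{\vec h_1}\,\theta(\vec u+\vec u')\,\chi(\vec u-t_1'\vec h_1)\,\e\bigl(af(\vec u+\vec u''+\tau\vec h_1)/q\bigr)
$$
for some fixed $\vec u',\vec u''\in\Z^n$.

Write $q=p_1\cdots p_k$ and $a/q\equiv\sum a_i/p_i\pmod 1$, and put $p=p_1$, so that $p\nmid a_1$. Replace $\vec u$ by $\vec u+p_2\vec h_2+\ldots+p_k\vec h_k$ and average over the integer points $\vec h_2,\ldots,\vec h_k$ of $[0,H)^n$. Since $TH=B$, only $O(B^n)$ vectors $\vec u$ contribute. The factor $\theta$ does not depend on $\vec h_1$, and for $i\ge2$ the exponential with denominator $p_i$ does not depend on $\vec h_i$. The product of the other factors is
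$$
\Psi_{\vec u}(\vec h_1,\ldots,\vec h_k)=\chi\Bigl(\vec u-t_1'\vec h_1+\sum_{i\ge2}p_i\vec h_i\Bigr)\,
\e\Bigl(\frac{a_1}{p}f\Bigl(\vec u+\vec u''+\tau\vec h_1+\sum_{i\ge2}p_i\vec h_i\Bigr)\Bigr).
$$
We apply the Cauchy inequality once for each $\vec h_i$, duplicating that variable and discarding the factors that do not depend on it. Together with the H\"older inequality in $\vec u$, this gives
$$
|\Sigma|^{2^k}\ll\E_{\vec h^0,\vec h^1}\,B^{-n}\sum_{\vec u}\ \prod_{\epsilon\in\{0,1\}^k}\mathcal C^{|\epsilon|}\Psi_{\vec u}(\vec h_1^{\epsilon_1},\ldots,\vec h_k^{\epsilon_k}),
$$
where $\mathcal C$ is complex conjugation.

The sum over $\vec u$ is a sum of $\e(g(\vec u)/p)$ over a box with sides at most $B$, where $\deg g\le d-k$. Put $\vec v_i=\vec h_i^1-\vec h_i^0$ and $F_{\vec v}=\partial_{\vec v_1}\cdots\partial_{\vec v_k}F$, where $\partial$ denotes a directional derivative. The part of $g$ of degree $d-k$ is
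$$
\pm a_1W^d\tau p_2\cdots p_k\,F_{\vec v},
$$
and the scalar is a unit modulo $p$ because $0<|\tau|<p$ and $H$ is large.

Call $\vec v=(\vec v_1,\ldots,\vec v_k)$ \emph{bad} if the zero set of $\nabla F_{\vec v}$ over $\overline\F_p$ has dimension greater than $n/2$. If $\vec v$ is not bad, we complete the sum and apply Lemma~\ref{lem:Katz} to $g$ plus an arbitrary linear form. This bounds the sum over $\vec u$ by
$$
O\bigl((B/p+\log p)^np^{3n/4}\bigr)=O(B^np^{-n/4})=O(B^nH^{-n/2}).
$$

Now consider the cone $\{(\vec v,\vec u):\nabla F_{\vec v}(\vec u)=\vec0\}$ in $\overline\F_p^{\,(k+1)n}$. On the $n$-dimensional subspace $\vec v_1=\ldots=\vec v_k=\vec u$ its equations are
$$
(d-1)\cdots(d-k)\nabla F(\vec u)=\vec 0,
$$
which force $\vec u=\vec 0$ when $p$ is large. So the cone has dimension at most $kn$, and the bad $\vec v$ form a set of dimension less than $kn-n/2$. By semicontinuity of fibre dimension for the corresponding projective family over $\Z$, this set is defined by polynomials depending only on $F$. It therefore has $O(H^{kn-n/2})$ points with coordinates in $(-H,H)$. Hence $\vec v$ is bad with probability $O(H^{-n/2})$.

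Altogether $\Sigma\ll H^{-n/2^{k+1}}$, and this is at most $X^{-3}$ by~\eqref{eq:n}.
\end{proof}

For $v\in\Z$ define
$$
J(v)=\frac1L\sum_{q\in\cQ}c_q(v),\qquad c_q(v)=\sum_{\substack{a\bmod q\\ \gcd(a,q)=1}}\e(av/q),\qquad L=\sum_{q\in\cQ}\varphi(q).
$$
Then $J$ is real, $|J|\le1$ and $J(0)=1$. We have $L\gg Q^2(\log T)^{-k}$. If $0<|v|\ll X$, then $v$ has $O(1)$ prime factors above $T$, so $\sum_{T<p\le2T}|c_p(v)|\ll T$. By multiplicativity,
\begin{equation}\label{eq:J}
J(v)\ll Q^{-1}(\log T)^k\qquad\text{for }0<|v|\ll X .
\end{equation}

\begin{lem}\label{lem:J}
If $f$ has no integer zero in $B\fC$, then $\E\av{J}_Z^2\ll X^{-2}T^{-1/2}$.
\end{lem}

\begin{proof}
Expand the square as a sum over $\vec t$ and $\vec t'$. By Lemma~\ref{lem:vdC} with $\theta=J\circ f$, the terms with $\vec t\ne\vec t'$ contribute $O(X^{-3})$. By~\eqref{eq:J}, the others contribute $O(T^{-m}Q^{-2}(\log T)^{2k})$. It remains to use~\eqref{eq:key}.
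\end{proof}

\section{Entropy Modulo Prime Powers}\label{sec:entropy}

In this section $Z$ is uniform on a fixed cell with modulus $w$, and $p$ is a prime with
$$
H/\log H\le p\le 2H/\log H .
$$
We write $\Ent$ for Shannon entropy to base $p$; see~\cite{CT} for its basic properties.

A \emph{system} $\cS$ is a finite list of pairs $(g_i,a_i)$, independent of $H$, where $g_i$ is an integer polynomial in the entries of $Z$ and $a_i\ge0$ is an integer. Let $\Ent(\cS)$ be the joint entropy of the residues $g_i(Z)\bmod p^{a_i}$. The \emph{deficiency} of $\cS$ is
$$
\Delta(\cS)=\sum_ia_i-\Ent(\cS).
$$
We use two operations on systems.
\begin{itemize}
\item The truncation $\cS^{[u]}$ consists of the pairs $(g_i,\min\{a_i,u\})$.
\item For a fixed integer matrix $D$, the system $\partial_D\cS$ consists of the pairs $(\partial_D^jg_i,\,a_i-j)$ with $0\le j<a_i$.
\end{itemize}
Since truncation does not increase entropy, and $a-u\le\binom a{u+1}$, we have
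\begin{equation}\label{eq:trunc}
\Delta(\cS)\le\Delta(\cS^{[u]})+\sum_i\binom{a_i}{u+1}.
\end{equation}

The next inequality uses the divisibility of finite differences along a progression modulo $p$, which also underlies Linnik's $p$-adic method~\cite{Lin}.

\begin{lem}\label{lem:line}
If $a_i\le v$ for all $i$, then
$$
\sum_{u=0}^{v-1}\bigl(\Delta(\cS)-\Delta(\cS^{[u]})\bigr)\le\Delta(\partial_D\cS)+o(1).
$$
\end{lem}

\begin{proof}
For $0\le u<v$, let $A_u$ be the list of the numbers $g_i(Z+upwD)$ modulo $p^{a_i}$. Let $A_u'$ be the list of the same numbers modulo $p^{\min\{a_i,u\}}$. Taylor's formula gives
$$
g_i(Z+upwD)=\sum_{j\ge0}u^j(pw)^j\,\frac{\partial_D^jg_i(Z)}{j!},
$$
where the quotients are integers. Modulo $p^{a_i}$ only the terms with $j<a_i$ remain, and the Vandermonde matrix $(u^j)_{0\le u,j<a_i}$ is invertible for large $p$. Hence $A_0,\ldots,A_{v-1}$ determine every $\partial_D^jg_i(Z)$ modulo $p^{a_i-j}$.

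The same formula shows that the $u$th finite difference of $g_i$ with step $pwD$ is divisible by $p^u$. Hence $A_0,\ldots,A_{u-1}$ determine $A_u'$. By the chain rule,
$$
\Ent(\partial_D\cS)\le\sum_{u<v}\Ent(A_u\mid A_0,\ldots,A_{u-1})\le\sum_{u<v}\bigl(\Ent(A_u)-\Ent(A_u')\bigr).
$$

The laws of $Z$ and $Z+upwD$ are at total variation distance $O(p/H)=o(1)$, and our lists take $p^{O(1)}$ values. Fano's inequality now gives
$$
\Ent(A_u)=\Ent(\cS)+o(1),\qquad \Ent(A'_u)=\Ent(\cS^{[u]})+o(1).
$$
The result follows because the exponents of $\partial_D\cS$ add up to $\sum_{u<v}\sum_i(a_i-\min\{a_i,u\})$.
\end{proof}

For $\psi:\Z_{\ge0}\to\R$ with $\psi(0)=0$, we say that $\cS$ is \emph{$\psi$-bounded} if
$$
\Delta(\cS)\le\sum_i\psi(a_i)+o(1).
$$
Define $(\cL\psi)(a)=\sum_{c=1}^a\psi(c)/c$. From $\frac1c\binom cr=\frac1r\binom{c-1}{r-1}$ we see that
\begin{equation}\label{eq:eigen}
\cL\psi=\psi/r\qquad\text{when }\psi(a)=\binom ar,\quad r\ge1 .
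\end{equation}

\begin{lem}\label{lem:contract}
If $\partial_D(\cS^{[v]})$ is $\psi$-bounded for every $v\ge1$, then $\cS$ is $\cL\psi$-bounded.
\end{lem}

\begin{proof}
Put $\phi=\cL\psi$ and
$$
\varepsilon_v=\Delta(\cS^{[v]})-\sum_i\phi(\min\{a_i,v\}).
$$
Changing the order of summation, we find
$$
\sum_{u<v}\bigl(\phi(\min\{a_i,v\})-\phi(\min\{a_i,u\})\bigr)=\sum_{c=1}^{\min\{a_i,v\}}\psi(c).
$$
Summed over $i$, the right side is the sum of $\psi$ over the exponents of $\partial_D(\cS^{[v]})$. Lemma~\ref{lem:line}, applied to $\cS^{[v]}$, therefore gives
$$
v\varepsilon_v\le\varepsilon_0+\ldots+\varepsilon_{v-1}+o(1).
$$
As $\varepsilon_0=0$, induction yields $\varepsilon_v\le o(1)$ for each $v$. Take $v=\max a_i$.
\end{proof}

Let $\Phi_1,\ldots,\Phi_R$ be the coefficients of $G_Z$, regarded as polynomials in $Z$. Given matrices $D_1,\ldots,D_\ell$, we write $\partial^\nu=\partial_{D_1}^{\nu_1}\cdots\partial_{D_\ell}^{\nu_\ell}$.

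\begin{lem}\label{lem:indep}
There are integer matrices $D_1,\ldots,D_\ell$ such that the Jacobian matrix of the polynomials $\partial^\nu\Phi_i$, where $\nu\in\cN$ and $1\le i\le R$, has generic rank $R\,\#\cN$.
\end{lem}

\begin{proof}
The rank is unaffected by translating and scaling $Z$ or by adding constants to the $\Phi_i$. So we may assume that $G_Z(\vec U)=F(Z\vec U)$. With new variables $V_1,\ldots,V_\ell$, put
$$
\vec w=(Z+V_1D_1+\ldots+V_\ell D_\ell)\vec U .
$$
Let $\cV_r$ be the complex span of the monomials $\vec V^\nu\vec U^\kappa$ with $\nu\in\cN$ and $|\kappa|=r$. Let $\pi$ be the operator that deletes the monomials with $\nu\notin\cN$.

Up to nonzero constants, the $\partial^\nu\Phi_i(Z)$ are the coordinates of $\pi F(\vec w)\in\cV_d$. The partial derivatives of $\pi F(\vec w)$ with respect to the entries of $Z$ are the products $U_c\,\pi F_j(\vec w)$, where $F_j=\partial F/\partial X_j$. It therefore suffices to find integer matrices $Z,D_1,\ldots,D_\ell$ for which
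\begin{equation}\label{eq:span}
\pi F_1(\vec w),\ldots,\pi F_n(\vec w)\quad\text{span }\cV_{d-1}.
\end{equation}

Let $\zeta$ be a nonzero linear functional on $\cV_{d-1}$. The complex tuples $(Z,D_1,\ldots,D_\ell)$ with $\zeta(\pi F_j(\vec w))=0$ for all $j$ form a closed cone. Every monomial in $\cV_{d-1}$ is a product of $d-1$ factors of the form $U_c$ or $V_iU_c$. By polarisation, some linear combination $\Lambda$ of such factors satisfies $\zeta(\pi\Lambda^{d-1})\ne0$. The tuples with $\vec w=\Lambda\vec v$, $\vec v\in\C^n$, form an $n$-dimensional subspace, on which
$$
\zeta(\pi F_j(\vec w))=\zeta(\pi\Lambda^{d-1})F_j(\vec v).
$$
Since $F$ is nonsingular, this subspace meets the cone only at the origin. So the cone has codimension at least $n$.

Up to scaling, $\zeta$ runs over a projective space of dimension $\dim\cV_{d-1}-1<R\,\#\cN\le n$. Thus the union of all the cones is not Zariski dense. Any integer tuple outside it satisfies~\eqref{eq:span}.
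\end{proof}

We can now show that the sections of $F$ do not concentrate on a sparse set of forms.

\begin{lem}\label{lem:transfer}
Let $\cE\subseteq\cG$ with $\#\cE\ll H^{dR-1}$. Then, on every cell, the probability that $G_Z\in\cE$ is at most $1/4+o(1)$.
\end{lem}

\begin{proof}
Take $D_1,\ldots,D_\ell$ from Lemma~\ref{lem:indep} and let $\cS_0$ consist of the $R$ pairs $(\Phi_i,d)$. By \emph{step $j$} we mean a truncation at an arbitrary positive level, followed by $\partial_{D_j}$. Starting from $\cS_0$, perform steps $1,\ldots,\ell_1$, then truncate at level $s$, and then perform steps $\ell_1+1,\ldots,\ell$. Only finitely many systems arise in this way.

Let $\cS$ be one of the final systems. Its pairs have the form $(\partial^\nu\Phi_i,a)$ with
$$
1\le a\le\min\{d-|\nu|,\,s-|\nu''|\},
$$
and each index $(\nu,i)$ occurs at most once. In particular $\nu\in\cN$. If there are $r$ pairs, Lemma~\ref{lem:indep} shows that the Jacobian matrix of their polynomials has a nonzero $r\times r$ minor.

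Each residue class of $Z$ modulo $p$ has probability $O(p^{-n(s+m)})$. Hence the minor vanishes modulo $p$ with probability $O(1/p)$. Outside this event, the $r$ polynomials take any given value modulo $p$ with probability $O(p^{-r})$. This follows from B\'ezout's theorem, after fixing the variables that do not index the minor. Thus $\Delta(\cS^{[1]})=o(1)$, and by~\eqref{eq:trunc} the system $\cS$ is $\binom a2$-bounded.

We now work backwards. Let $\cS$ be any system obtained after step $\ell_1$. Applying Lemma~\ref{lem:contract} and~\eqref{eq:eigen} $\ell_2$ times, we see that $\cS^{[s]}$ is $2^{-\ell_2}\binom a2$-bounded. By~\eqref{eq:trunc}, $\cS$ is $\psi$-bounded with
$$
\psi(a)=2^{-\ell_2}\binom a2+\binom a{s+1}.
$$
After $\ell_1$ further applications of Lemma~\ref{lem:contract} we obtain
$$
\Delta(\cS_0)\le R\left(2^{-\ell}\binom d2+(s+1)^{-\ell_1}\binom d{s+1}\right)+o(1).
$$
Here $R\le2^d$, while $2^\ell$ and $s^{\ell_1}$ are at least $8^d$. Therefore $\Delta(\cS_0)\le2^{1-d}+o(1)$, and so
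$$
\Ent(G_Z)\ge dR-1/4+o(1).
$$
On the other hand, if $G_Z\in\cE$ with probability $\vartheta$, then
$$
\Ent(G_Z)\le\log_p2+\vartheta\log_p(1+\#\cE)+(1-\vartheta)\log_p\#\cG\le dR-\vartheta+o(1).
$$
The two bounds give $\vartheta\le1/4+o(1)$.
\end{proof}

\section{A Variance Bound for Random Forms}\label{sec:random}

Let $\fM\subseteq\R/\Z$ be the union of the disjoint arcs $\|\alpha-a/r\|\le P/X$ with $1\le r\le P$ and $\gcd(a,r)=1$. Fix a smooth compactly supported function $\rho$ which equals $1$ on $[-C,C]$. Let $\delta$ be the indicator function of $0\in\Z$, and define $K$ and $E$ by
\begin{equation}\label{eq:decomp}
K(v)=\int_\fM\e(\alpha v)\,d\alpha,\qquad \delta(v)=K(v)+\rho(v/X)J(v)+E(v).
\end{equation}

\begin{lem}\label{lem:variance}
All but $O(H^{dR-1})$ forms $G\in\cG$ satisfy $|\av{E}_G|\le X^{-1}H^{-1/2}$.
\end{lem}

\begin{proof}
Let $G$ be uniform on $\cG$. By Chebyshev's inequality it suffices to prove
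\begin{equation}\label{eq:var}
\E|\av{E}_G|^2\ll X^{-2}H^{-2}.
\end{equation}
We have $E(v)=\int_0^1\eta(\alpha)\e(\alpha v)\,d\alpha$, where
$$
\eta(\alpha)=1-\mathbf 1_\fM(\alpha)-\widehat J(\alpha),\qquad \widehat J(\alpha)=\sum_{v\in\Z}\rho(v/X)J(v)\e(-\alpha v).
$$
The term $v=0$ cancels the constant $1$. So Parseval's identity and~\eqref{eq:J} give
\begin{equation}\label{eq:L2}
\int_0^1|\eta(\alpha)|^2\,d\alpha\ll P^3X^{-1}+XQ^{-2}(\log T)^{2k}.
\end{equation}

Write
$$
G(1,H,\ldots,H^{s-1},\vec t)=A_0+A_1t_1+\ldots+A_mt_m+G^*(\vec t),
$$
where $G^*$ collects the terms of degree at least $2$. Then $A_0,\ldots,A_m,G^*$ involve disjoint sets of coefficients of $G$, so they are independent.

At $(1,H,\ldots,H^{s-1})$ the monomials of degree $d$ in $U_1,\ldots,U_s$ take all the values $H^j$ with $0\le j\le(s-1)d$. Choose one monomial for each $j$ and fix the coefficients of the others. A prescribed value of $A_0$ then determines the chosen coefficients modulo $H$, one after another, and determines the last one exactly. So each value of $A_0$ has probability $O(H^{-(s-1)d-d})=O(1/X)$, and clearly $A_0\ll X$. The same argument with monomials of degree $d-1$ shows that, for $i\ge1$, each value of $A_i$ has probability $O(T/X)$ and $A_i\ll X/T$.

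We may therefore majorise the law of each $A_i$ by a weight $V^{-1}\kappa(A_i/V)$, with $V=X$ for $i=0$ and $V=X/T$ otherwise. Here $\kappa\ge0$ is a fixed Schwartz function whose Fourier transform is supported in $[-1,1]$. Fixing $G^*$, opening the square and applying Poisson summation in $A_0,\ldots,A_m$, we get
$$
\E|\av{E}_G|^2\ll T^{-2m}\sum_{\vec t,\vec t'\in(0,T)^m}\iint|\eta(\alpha)\eta(\alpha')|\,d\alpha\,d\alpha',
$$
where the integral is over the region
$$
\|\alpha-\alpha'\|\le1/X,\qquad\|\alpha t_i-\alpha't_i'\|\le T/X\quad(1\le i\le m).
$$
In this region both $\|\alpha(t_i-t'_i)\|$ and $\|\alpha'(t_i-t'_i)\|$ are at most $2T/X$. Using $2|\eta(\alpha)\eta(\alpha')|\le|\eta(\alpha)|^2+|\eta(\alpha')|^2$, we obtain
\begin{equation}\label{eq:var2}
\E|\av{E}_G|^2\ll X^{-1}\int_0^1|\eta(\alpha)|^2\left(\frac{\Upsilon(\alpha)}{T}\right)^md\alpha,
\end{equation}
where $\Upsilon(\alpha)$ counts the integers $|\tau|<T$ with $\|\alpha\tau\|\le2T/X$.

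By~\eqref{eq:L2} and~\eqref{eq:key}, the $\alpha$ with $\Upsilon(\alpha)=1$ contribute $O(X^{-2}T^{-1/2})$ to~\eqref{eq:var2}. This is acceptable since $s\ge5$.

Now suppose that $\Upsilon(\alpha)>1$. Then $\alpha=a/r+\beta$ with $\gcd(a,r)=1$, $r<T$ and $|\beta|\le2T/X$. Every $\tau$ counted by $\Upsilon(\alpha)$ satisfies $\|a\tau/r\|\le4T^2/X<1/r$. Hence $r\mid\tau$, and then $|\beta\tau|\le2T/X$. Since some such $\tau$ is nonzero,
$$
\frac{\Upsilon(\alpha)}T\ll\frac1{r(1+X|\beta|)}.
$$
Moreover, as $r<T$ and $k\le d-3$, this $\alpha$ is at distance $\gg1/(QT)\ge T/X$ from every reduced fraction with denominator in $\cQ$. Poisson summation and the rapid decay of the Fourier transform of $\rho$ give $\widehat J(\alpha)\ll X^{-1}$. Thus $\eta(\alpha)\ll1$, and in fact $\eta(\alpha)\ll X^{-1}$ unless $r>P$ or $X|\beta|>P$.

Summing over $a$ and $r$ and integrating over $\beta$, we see that these $\alpha$ contribute $O(X^{-2}P^{2-m}+X^{-4})$ to~\eqref{eq:var2}. Since $m\ge24$, this proves~\eqref{eq:var}.
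\end{proof}

\section{Major Arcs on Linear Sections}\label{sec:major}

\begin{lem}\label{lem:major}
There are a constant $c>0$ and a fixed finite family of cells with the following property. For every large $H$ there is a cell in the family on which $\av{K}_Z\ge c/X$ with probability at least $3/4$.
\end{lem}

\begin{proof}
Put
\begin{align*}
S_Z(a/r)&=r^{-m}\sum_{\vec t\bmod r}\e\bigl(af(\vec x+Y\vec t)/r\bigr),\\
I_Z(\gamma)&=\int_{\R^m}\omega(\boldsymbol\tau)\,\e\bigl(\gamma W^dF((\vec z_s+Y\boldsymbol\tau)/H)\bigr)\,d\boldsymbol\tau,
\end{align*}
and consider the real numbers
$$
M_A(Z)=\sum_{r\le A}\ \sum_{\substack{a\bmod r\\ \gcd(a,r)=1}}S_Z(a/r)\int_{-A}^AI_Z(\gamma)\,d\gamma .
$$
Let $r,|\gamma|\le P$. Splitting $\vec t$ into classes modulo $r$, we see that the function $\phi(v)=\e((a/r+\gamma/X)v)$ satisfies $\av{\phi}_Z=S_Z(a/r)I_Z(\gamma)+O(P^2/H)$. Hence
\begin{equation}\label{eq:KM}
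X\av{K}_Z=M_P(Z)+O(P^5/H)=M_P(Z)+o(1).
\end{equation}

The sum $S_Z(a/r)$ depends only on $Z\bmod r$, and $I_Z(\gamma)$ depends only on $Z/H$. Let $\E_r$ denote the average over all $Z\bmod r$, and $\E_\infty$ the Lebesgue average over $Z/H\in\fB_0$. We claim that
\begin{equation}\label{eq:local}
\E_r|S_Z(a/r)|\ll r^{-3},\qquad\E_\infty|I_Z(\gamma)|\ll(1+|\gamma|)^{-2}.
\end{equation}

Under $\E_r$ the pair $(\vec x,Y)$ is uniform modulo $r$. By the Chinese remainder theorem, the first bound follows if we obtain $O(r^{-4})$ for prime powers $r=p^j$.

If $j=1$, the points $\vec x+Y\vec t$ are pairwise independent. So Lemma~\ref{lem:Katz} gives $\E_p|S_Z(a/p)|^2\ll p^{-m}+p^{-n}$, the finitely many exceptional primes being absorbed in the constant.

If $j\ge2$, put $i=\lfloor j/2\rfloor\ge j/3$. Shifting $\vec t$ by multiples of $p^{j-i}$ shows that $|S_Z(a/p^j)|$ is at most the proportion of $\vec t$ with
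$$
Y^{\mathsf T}\nabla f(\vec x+Y\vec t)\equiv\vec 0\pmod{p^i}.
$$
For fixed $\vec t$, the vector $\vec u=\vec x+Y\vec t$ is independent of $Y$, and we may regard it as uniform on $\Z_p^n$. If $|\nabla f(\vec u)|_p\ge p^{-i/2}$, the congruence holds with probability at most $p^{-mi/2}$. Otherwise the nonsingularity of $F$ gives $|\vec b+W\vec u|_p^{d-1}\ll p^{-i/2}$, uniformly in $p$. This event has probability $O(p^{-ni/(2d)})$. Since $m\ge24$ and $n\ge24d$, both probabilities are $O(p^{-4j})$.

For the second bound in~\eqref{eq:local}, let $|\gamma|\ge1$ and write the phase as $\gamma g(\boldsymbol\tau)$. Use a smooth function of $|\gamma|^{1/3}\nabla g$ to separate the region where $|\nabla g|\ge|\gamma|^{-1/3}$. There each integration by parts gains a factor $|\gamma|^{-1/3}$. Therefore
$$
I_Z(\gamma)\ll|\gamma|^{-2}+\operatorname{meas}\{\boldsymbol\tau\in[0,1]^m:\ |\nabla g(\boldsymbol\tau)|\le2|\gamma|^{-1/3}\}.
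$$
For fixed $\boldsymbol\tau$, put $\vec u=(\vec z_s+Y\boldsymbol\tau)/H$, so that $\nabla g=W^d(Y/H)^{\mathsf T}\nabla F(\vec u)$. The pair $(\vec u,Y/H)$ has bounded density and bounded support. Also $\vec u\in\fC$, whence $|\nabla F(\vec u)|\gg1$. So the measure above has expectation $O(|\gamma|^{-m/3})$. This proves~\eqref{eq:local}.

For $|\gamma|\le P$, the integral $I_Z(\gamma)$ has Lipschitz constant $O(P)$ as a function of $Z/H$. Hence, for $r\le P$,
$$
\E|S_Z(a/r)I_Z(\gamma)|=\E_r|S_Z(a/r)|\cdot\E_\infty|I_Z(\gamma)|+O(P^2/H),
$$
and the same holds without absolute values. By~\eqref{eq:KM} and~\eqref{eq:local}, for fixed $A\ge1$ we have
\begin{equation}\label{eq:tail}
\E|X\av{K}_Z-M_A(Z)|\ll A^{-1}+o(1),\qquad \E M_A(Z)=\mathfrak S\mathfrak J+O(A^{-1})+o(1).
\end{equation}
Here $\mathfrak S$ is the usual singular series of $f$, and $\mathfrak J=\int_\R\E_\infty I_Z(\gamma)\,d\gamma$.

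The series $\mathfrak S$ converges absolutely by~\eqref{eq:local}. Its Euler factors are the $p$-adic densities of $f$, which are positive by Hensel's lemma. So $\mathfrak S>0$. By~\eqref{eq:local} again, $W^dF(\vec u)$ has a continuous density when $\boldsymbol\tau$ is drawn with density $\omega$, and $\mathfrak J$ is its value at $0$. The density of $\vec u$ is locally bounded below by positive constants in the interior of $\fC$, where $F$ has a nonsingular zero. So $\mathfrak J>0$.

Put $c=\mathfrak S\mathfrak J/4$ and fix a large integer $A$. Partition the matrices $Z$ into cells with modulus $A!$ and with small boxes, and let $M(Z)$ be the mean of $M_A$ over the cell containing $Z$. If $A$ is large enough and the boxes are small enough, then~\eqref{eq:tail} gives
$$
\E M\ge3c\qquad\text{and}\qquad\E|X\av{K}_Z-M|\le c/8
$$
for all large $H$. Thus on some cell the mean of $M-8|X\av{K}_Z-M|$ is at least $2c$. On that cell $M\ge2c$, and $|X\av{K}_Z-M|$ has mean at most $M/8$. By Markov's inequality, $X\av{K}_Z\ge M/2\ge c$ there with probability at least $3/4$.
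\end{proof}

\section{Proof of Theorem~\ref{thm:integral}}\label{sec:proof2}

It suffices to show that $f$ has an integer zero in $B\fC$ for every large $H$. Suppose that this fails for arbitrarily large $H$. Passing to a subsequence, we may assume that Lemma~\ref{lem:major} supplies the same cell for all these $H$. On this cell:
\begin{itemize}
\item $\av{K}_Z\ge c/X$ with probability at least $3/4$;
\item $|\av{E}_Z|\le X^{-1}H^{-1/2}$ with probability at least $3/4-o(1)$, by Lemmas~\ref{lem:variance} and~\ref{lem:transfer};
\item $|\av{J}_Z|\le X^{-1}H^{-1/2}$ with probability $1-o(1)$, by Lemma~\ref{lem:J} and Chebyshev's inequality, since the cell has probability $\gg1$.
\end{itemize}
So for large $H$ some $Z$ has all three properties. The values $f(\vec x+Y\vec t)$ occurring in these averages are nonzero and lie in $[-CX,CX]$. Therefore~\eqref{eq:decomp} gives
$$
0=|\av{\delta}_Z|=|\av{K}_Z+\av{J}_Z+\av{E}_Z|\ge\frac{c-2H^{-1/2}}{X},
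$$
which is false for large $H$. \qed

\section{Proof of Theorem~\ref{thm:rational}}

Suppose that $F$ has a nonsingular zero $\vec x_v$ at every place $v$. Let $\cP$ be a finite set of places that contains $\infty$. We must find a nonsingular rational zero which is projectively close to $\vec x_v$ for $v\in\cP$.

First let $\sigma=0$. After scaling, $\vec x_p\in\Z_p^n$ for all $p$. Let $W$ be a high power of the product of the primes in $\cP$, and choose $\vec b\in\Z^n$ with $\vec b-\vec x_p\in W\Z_p^n$ for these primes. For every prime $p$, the vector $(\vec x_p-\vec b)/W$ is then a nonsingular zero of $F(\vec b+W\vec x)$ in $\Z_p^n$. Theorem~\ref{thm:integral}, with $N=0$ and a narrow cone around $\vec x_\infty$, gives arbitrarily large integer zeros $\vec x$. The points $\vec b+W\vec x$ have the required properties.

The general case follows by a standard slicing argument. By Bertini's theorem, the restriction of $F$ to a general subspace of dimension at most $n-\sigma$ is nonsingular. So we can choose a rational subspace $V$ of dimension $n-\sigma-1$ such that $F|_V$ is nonsingular, and such that $F|_{V+\Q\vec w}$ is nonsingular for all rational $\vec w$ in a nonempty Zariski open set $\Omega$ disjoint from $V$. By the Chevalley--Warning theorem and Hensel's lemma, $F|_V$ has a nontrivial $p$-adic zero for all but finitely many $p$. We add the exceptional primes to $\cP$.

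Since $n-\sigma\ge3$, the hypersurface $F=0$ is geometrically irreducible. The points at which the differential of $F$ vanishes on $V$ form a proper closed subset of it, because $F|_V$ is nonsingular. Moving $\vec x_v$ slightly, we may assume that it avoids this subset for each $v\in\cP$.

Now choose a rational $\vec w\in\Omega$ very close to $\vec x_v$ for all $v\in\cP$. By the implicit function theorem, $F$ has a zero in $\vec w+V\otimes\Q_v$ close to $\vec x_v$ for these $v$. Thus $F|_{V+\Q\vec w}$ is a nonsingular form in $n-\sigma\ge\lambda^d$ variables with nontrivial zeros at all places. The case $\sigma=0$, applied to this form, finishes the proof. \qed

\section{Comments}

Our choice of parameters in~\eqref{eq:n} shows that, for large $d$, Theorem~\ref{thm:rational} holds under the condition
$$
n-\sigma\ge\lambda_0^d\exp\left(\frac{C_0\,d\log\log d}{\log d}\right)
$$
with an absolute constant $C_0$. We have not optimised the second factor, and we claim no improvement on~\cite{DW2} in small degrees.

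Two features of the argument determine the value of $\lambda_0$. First, Lemma~\ref{lem:variance} has square-root cancellation in the points of the section and in the frequencies at the same time, which leads to~\eqref{eq:key}. Second, Lemma~\ref{lem:vdC} holds for every pair $\vec t\ne\vec t'$, although the directions $\vec y_i$ have size only $B^{1/s}$. So each coordinate on the section can run over an interval of length almost $B$.

Unlike~\cite{Birch,DW2}, we do not obtain an asymptotic formula for the number of zeros. Lemma~\ref{lem:transfer} controls only typical sections, and these cannot detect an excess of zeros on a sparse set. Finally, our threshold is still exponential in $d$. We do not know whether a subexponential number of variables suffices for all nonsingular forms over $\Q$.

\end{document}
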